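\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\eps{\varepsilon}
\def\OO{{\mathcal{O}}}
\def\MM{{\mathcal{M}}}
\def\NN{{\mathcal{N}}}
\def\UU{{\mathcal{U}}}
\def\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the defocusing NLS]{Finite-time blow-up for the energy-supercritical defocusing NLS on $\mathbb{R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth finite-energy solutions of the defocusing equation
\begin{equation*}
(i\partial_t+\Delta)u=u|u|^{p-1},\qquad x\in\R^d,
\end{equation*}
that blow up in finite time, for every $d\geq 3$ and every odd $p\geq 7$. In dimension three these are all the energy-supercritical odd powers.
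\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{Intro}

Let $d\geq3$ and let $p\geq3$ be an odd integer. Smooth solutions of the defocusing equation
\begin{equation}\label{eq1}
(i\partial_t+\Delta)u=u|u|^{p-1}
\end{equation}
on $\R^d$ conserve the mass and the energy,
\begin{equation*}
\int_{\R^d}|u|^2\,dx,\qquad \frac12\int_{\R^d}|\nabla u|^2\,dx+\frac1{p+1}\int_{\R^d}|u|^{p+1}\,dx.
\end{equation*}
The equation is energy-supercritical if its scaling exponent $s_c=d/2-2/(p-1)$ exceeds $1$. Write $H^\infty=\bigcap_sH^s(\R^d)$. Our result is the following.

\begin{theorem}\label{Main1} (Main theorem) Let $d\geq3$ and let $p\geq7$ be odd. There are $T\in(0,\infty)$ and a solution $u\in C^\infty([0,T):H^\infty)$ of \eqref{eq1} such that
\begin{equation*}
\limsup_{t\uparrow T}\|u(t)\|_{L^\infty(\R^d)}=\infty.
\end{equation*}
\end{theorem}

Together with \cite{CKSTT} and the subcritical theory \cite{Caz}, this settles the question of global regularity on $\R^3$ for odd powers: all $H^\infty$ solutions are global if and only if $p\leq5$.

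In the energy-critical case, large solutions are global in Euclidean space \cite{B,CKSTT,RV,V}. Ionescu and Pausader \cite{IoPa} showed that this survives the presence of many trapped geodesics, by proving it on $\R\times\T^3$, and it is now known on tori of every dimension \cite{Kw}. Whether the defocusing sign still prevents singularities when $s_c>1$ is a long-standing question, see \cite{BoProb}. Tao \cite{TaoNLS} obtained blow-up in the supercritical range for specially designed systems. For the scalar equation, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained blow-up for $(d,p)=(5,9),(6,5),(8,3),(9,3)$, from imploding solutions of the compressible Euler equations. Nonradial and periodic versions are in \cite{CGSS}. The preprint \cite{OAI} constructs stable self-similar blow-up on $\T^{12}$ for a large odd power. All these scalar examples have $s_c>2$. We know of no earlier example for the septic equation on $\R^3$, where $s_c=7/6$.

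Our singularity is a cascade of resonant interactions between wave packets. The proof has three parts.
\begin{enumerate}
\item A self-reproducing family of packets. In section \ref{geometry} we arrange finitely many ring-shaped packets of frequency $K$ so that they produce a similar arrangement at frequency $RK$, $R\gg1$, closer to the axis of symmetry. The required small divisor bound is proved in section \ref{lastsection}.

\item Approximate solutions. In sections \ref{envelopes} and \ref{approx} we solve the envelope equations to all orders. This gives a singular function that solves a slight perturbation of \eqref{eq1}, with an error that vanishes to infinite order at the singular time.

\item Removal of the error. The approximate solution is exponentially unstable, so ordinary perturbation theory does not apply. In section \ref{proofthm} we add very weak and very fast waves to the data. Their density is modulated so as to cancel the unstable term of the linearized equation.
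\end{enumerate}

The main difficulty in the first two parts is efficiency. When the frequency grows by a factor $R$, the cascade can afford to lose only a factor $R^{2s_c-2}$ of its energy, which is $R^{1/3}$ for the septic equation on $\R^3$. We therefore accelerate a weak signal in about $R^2$ small steps, each of them lossless to all orders. Every step uses up several auxiliary packets. These are grown from negligible seeds by parametric amplification, from only $O(\log R)$ large packets, and so only the large packets have to be reproduced. Supercriticality enters in \eqref{gain}.

Our interactions involve eight waves, which is the reason for the restriction $p\geq7$. The supercritical cubic and quintic equations in dimensions $d\geq4$ are not covered, and we make no claim of stability.

Several ideas are borrowed. Tao \cite{TaoNS} proposed building a singularity as a machine that makes smaller copies of itself. Designed resonant sets go back to \cite{CKSTT2}, and layer-by-layer constructions of forced singularities to \cite{CoMZ}. Ring-shaped singularities occur in the focusing problem \cite{Ra}. We use multiphase geometric optics \cite{JMR,CDS} and adiabatic expansions \cite{Ne}. Parametric amplification and adiabatic passage are standard in optics \cite{Boyd}, and steering some modes through products of others is a familiar device in control theory \cite{AS}.

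\section{Preliminaries}\label{prelim}

Let $q=(p-1)/2\geq3$ and $\NN(u)=|u|^{2q}u$. After a dilation we replace $\Delta$ by $\Delta/2$, so that a wave vector equals its group velocity.

{\bf Two linear estimates.} We use the dual form of the local smoothing estimate \cite{CS}: for $s\in\R$ and $0\leq t\leq1$,
\begin{equation}\label{kato}
\Big\|\int_0^te^{i(t-t')\Delta/2}F(t')\,dt'\Big\|_{H^s}\lesssim_s\|\langle x\rangle F\|_{L^2([0,t]:H^{s-1/2})}.
\end{equation}

\begin{lemma}\label{local}
Let $(i\partial_t+\Delta/2)v=Wv$ on $[0,t]$, with $W$ real. Assume that $\|v\|_{L^\infty H^l}\lesssim_l a\lambda^l$ for all $l\geq0$. If $\lambda\geq1$ and $\rho\geq\max(\lambda t,1/\lambda)$, then for all $l,n$
\begin{equation*}
\|v(t)\|_{H^l(\{\operatorname{dist}(x,\operatorname{supp}v(0))\geq\rho\})}\lesssim_{l,n}a\lambda^l(\lambda t/\rho)^n.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
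Fix a large $l$. Let $N_i$ be the $L^\infty_tL^2_x$ norm of $v$ at distance at least $i\rho/(2l)$ from the initial support. Local conservation of mass, followed by interpolation between $L^2$ and $H^l$, gives $N_{i+1}\lesssim_l(\lambda t/\rho)a^{1/l}N_i^{1-1/l}$. Hence $N_l\lesssim_la(\lambda t/\rho)^{l/2}$. We conclude by interpolating once more.
\end{proof}

{\bf Approximate solutions.} Fix $0\leq\vartheta\in C_0^\infty((1/2,2))$, nondecreasing on $(1/2,1)$, with $\sum_j\vartheta(2^js)^2=1$ for $s>0$. We call
\begin{equation}\label{beta}
\beta(s)=\sum_{j\geq0}\beta_j\vartheta(2^js)^2
\end{equation}
admissible if $0\leq\beta_j\leq2^{-j}$. In this case $|\beta^{(l)}(s)|\lesssim_ls^{1-l}$. Sections \ref{geometry}--\ref{approx} prove the following.

\begin{proposition}\label{KeyProp}
There are $t_0>0$ and $C_0$ with the following property. For every admissible $\beta$ there is $U\in C([-t_0,0):H^\infty)$, supported in $|x|\leq1$, such that $\limsup_{t\uparrow0}\|U(t)\|_{L^\infty}=\infty$ and, for all $l,n\geq0$,
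\begin{equation}\label{Ubounds}
\begin{split}
\|U(t)\|_{H^l}&\lesssim_l|t|^{-C_0(l+1)},\\
\big\|(i\partial_t+\Delta/2)U-\NN(U)-\beta(|t|)|U|^{2q-2}U\big\|_{H^l}&\lesssim_{l,n}|t|^n.
\end{split}
\end{equation}
The implicit constants do not depend on $\beta$.
\end{proposition}

In section \ref{proofthm} the term containing $\beta$ will be supplied by the mean density of the fast waves.

\section{The wave packets}\label{geometry}

\subsection{Scales} Write points of $\R^d$ as $(x',z)\in\R^{d-1}\times\R$, let $r=|x'|$, and take $U=r^{-(d-2)/2}v(t,r,z)$. The equation in \eqref{Ubounds} becomes
\begin{equation*}
(i\partial_t+\tfrac12\Delta_{r,z})v=r^{-\gamma}|v|^{2q}v+\beta r^{d-2-\gamma}|v|^{2q-2}v+c_dr^{-2}v,\qquad\gamma=(d-2)q.
\end{equation*}

Fix $0<\eps\ll\delta\ll1$, depending on $d$ and $p$. Let $\nu_j\uparrow\infty$ very slowly, with $\nu_{j+1}/\nu_j\to1$. Starting from a large $K_1$, define sequences by
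\begin{equation*}
\Lambda_j=K_j^{\delta/4},\qquad R_j=\Lambda_j^{1/\nu_j},\qquad K_{j+1}=R_jK_j.
\end{equation*}
Then $\log R_{j+1}/\log R_j\to1$, and we may assume $R_j\geq2^j$. We describe generation $j$, for $j$ large, and usually omit the index. Set
\begin{equation*}
\mu=R^\delta,\quad\sigma=R^{-\eps},\quad\Gamma=(\log R)^2,\quad h=R\mu,\quad Y=R^2\mu^{1/3},\quad\varrho=R^3\mu^{1/2},
\end{equation*}
and $w_j=\Lambda_j/K_j$, $r_j=\varrho_jw_j$. Let $\mathbf e_j=(-1,(-1)^j)/\sqrt2$ in the $(r,z)$ plane. Choose points $O_j\to0$ such that $O_j$ has first coordinate $r_j$ and $O_{j+1}-O_j$ is parallel to $\mathbf e_{j+1}$.

In sections \ref{geometry}--\ref{approx}, the coordinates $(t,x,y)\in\R^3$ of generation $j$ denote the time $(w_j/K_j)t$ and the point $O_j+w_j(x\mathbf e_{j+1}+(y+10t)\mathbf e_j)$. After a Galilean transformation and multiplication by a constant, the equation reads
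\begin{equation}\label{scaled}
\Big(i\partial_t+\frac{\Delta}{2\Lambda}\Big)v=\chi|v|^{2q}v+\Lambda^{-1}\big(\chi_1|v|^{2q-2}+\chi_2\big)v,\qquad\chi=(r_j/r)^\gamma.
\end{equation}
In the region that we use, $\chi_1$ and $\chi_2$ are real and bounded by a fixed power of $R$, together with their derivatives by $\nabla$ and $\min(1,|t|)\partial_t$, uniformly in $\beta$.

A velocity $(0,c)$ of generation $j+1$ is the velocity $(R(c+10),-10)$ of generation $j$. The lengths $h$ and $Y$ of generation $j-1$ become
\begin{equation*}
\ell_0=R^{2+3\delta/4+o(1)}\quad\text{(in $y$)},\qquad L_0=R^{3+\delta/12+o(1)}\quad\text{(in $x$)}.
\end{equation*}

\subsection{Reactions}\label{reactions} A \emph{beam} is a function $a\,e^{i\Lambda(k\cdot(x,y)-|k|^2t/2)}$, with envelope $a$ and carrier $k\in\R^2$. A \emph{reaction} is a relation between two groups of four carriers, counted with multiplicity, that have equal sums and equal sums of squared lengths. We use three kinds. For now we give nominal values of the carriers, and we identify a number $c$ with $(0,c)$.

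{\bf Amplifiers.} Let $(u_1,u_2,u_3)=(1,3+\sqrt3,3+2\sqrt3)$. Then $3u_1^l-2u_2^l+u_3^l=0$ for $l=1,2$. Hence, for $c\in\R$, $s\in\{1,10\}$ and small $\rho$, there are numbers $p_i=c-su_i+O(\rho^2)$ such that
\begin{equation}\label{amp}
3p_1+p_3\ \leftrightarrow\ 2p_2+k+\tilde k,\qquad k,\tilde k=(0,c)\pm\rho\omega,
\end{equation}
is a reaction for every unit vector $\omega$. We call $p_1,p_2,p_3$ the \emph{pumps}, $k$ the \emph{output}, and $\tilde k$ its \emph{twin}. The output is faster than all three pumps.

An \emph{outer} amplifier has $s=1$ and $\rho=R^{-100}$. It has many outputs with disjoint supports, called \emph{cells}, each with its own twin. These cells form a \emph{train}, and all have nominal velocity $c$. An \emph{inner} amplifier has $s=10$ and $\rho=1/R$. Its pumps are cells, and its single output is called a \emph{helper}.

{\bf Converters.} A converter is a reaction
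\begin{equation}\label{conv}
s+k_4+k_5+k_6\ \leftrightarrow\ s'+k_1+k_2+k_3.
\end{equation}
Here $s=(V,0)$ and $s'=(V',0)$ are two levels of a \emph{signal}, $k_4,k_5,k_6$ are cells with velocities $c_4,c_5,c_6$, and $k_i=(0,c_i)+\omega_i/R$, $i\leq3$, are helpers.

Let $c_*$ be a small constant. The \emph{type} $\Omega$ of a converter is either $0$ or a dyadic number in $[c_*/(2R),1]$. For each type choose $(c_1,\dots,c_6)$ within $1/10$ of $1000\cdot(1,5,6,2,3,7)$, with
\begin{equation*}
c_4+c_5+c_6=c_1+c_2+c_3,\qquad c_4^2+c_5^2+c_6^2=c_1^2+c_2^2+c_3^2+\Omega.
\end{equation*}
A common translation of the $c_i$ preserves these relations. Now \eqref{conv} is a reaction if
\begin{equation}\label{angles}
\sum_{i\leq3}\omega_i=(R(V-V'),0),\qquad2\sum_{i\leq3}c_i\omega_{i,y}=R(\Omega-V'^2+V^2)-3/R.
\end{equation}
With zero right-hand sides, this system has a nondegenerate solution, namely a suitably rotated equilateral triple. So it is smoothly solvable when the right-hand sides are $O(c_*)$.

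{\bf Emitters.} An emitter is a reaction of the form \eqref{conv} in which $s=(V,0)$ is a signal, $s'=(V,-10)$ is a pump of an outer amplifier of generation $j+1$, and all six $k_i$ are cells. Since $\{0,1,8,9\}$ and $\{-1,3,6,10\}$ have equal sums and equal sums of squares, we can take fixed cell velocities $(c_1,\dots,c_6)$ close to $(30,60,100,10,80,90)$. We choose them so that
\begin{equation}\label{irr}
(1/c_4-1/c_5)/(1/c_4-1/c_6)\notin\mathbb Q.
\end{equation}

We need twelve trains for each type of converter, six for the emitters, and one train of velocity $0$, whose cells are the initial signals. This makes $O(\log R)$ trains. Choosing the translations one type at a time, we arrange that the velocities of the trains are $(\log R)^{-3}$-separated, and that the velocities of all the outer pumps are too.

\subsection{Amplitudes} An amplifier has a length $\ell$, which is $\ell_0$ for outer amplifiers and a large constant for inner ones. Its first two pumps have amplitude $\alpha$, where $\chi\alpha^{2q}\ell=\Gamma^5$ at its center. The third has amplitude $\Gamma^{-4}\alpha$. In a converter, the cells have amplitude $M=R^{4\eps}$ and the helpers have amplitudes $R^{-\eps}M^{1-q}$, $R^{-\eps}$, $R^{-\eps}$. In an emitter, five cells have amplitude $\mu^{-d}$. The sixth, called the \emph{control}, has amplitude $\mu^{-d-2}$, as do all signals.

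The emitted pumps are normalized by $\alpha_*=\sigma\mu^{-d(2q+1)-4}$. We therefore put the outer amplifiers of generation $j+1$ at the radius $r^*_{j+1}$ given by
\begin{equation}\label{rstar}
(r_j/r^*_{j+1})^\gamma\alpha_*^{2q}\mu=\Gamma_{j+1}^5.\qquad\text{Thus}\quad R^{-O(\delta)}\leq r^*_{j+1}/r_j\leq\mu^{-14}.
\end{equation}
Since $r_{j-1}/r_j=R^{1-O(\delta)}$, we have $r_j^*/r_j=R^{1-O(\delta)}$. The amplitude $\alpha$ of the outer pumps of generation $j$ then satisfies
\begin{equation}\label{gain}
\alpha^{2q}=\Gamma^5\ell_0^{-1}(r_j^*/r_j)^\gamma=R^{\gamma-2-O(\delta)},\qquad\text{so}\quad\alpha\geq R^{1/7}.
\end{equation}
The condition $\gamma>2$ is exactly $s_c>1$. By \eqref{gain}, the outputs of every amplifier are weaker than its first two pumps by a factor of at least $R^\eps$.

\subsection{Positions}\label{positions} Each beam has a \emph{reference velocity} and is supported in a \emph{tube}, which is a union of rays of that velocity. The reference velocity is the nominal carrier, with two exceptions. A helper and its twin have reference velocity $(0,c_i)$ in their amplifier, and it changes smoothly to the nominal value before the converter. All levels of a signal share one reference velocity $(\dot x(t),0)$, which changes smoothly from $V$ to $V'$ in the middle of each converter. The tube of an output begins at the entrance of its amplifier.

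The outer amplifier of the train of velocity $c$ is centered at the point of the line $x=0$, $y=ct$ where $r=r_j^*$. Its pumps have dimensions $O(L_0)\times O(\ell_0)$. Thus all outer amplifiers operate at the same physical place, at times separated by much more than $\ell_0$.

Each outer pump of generation $j+1$ has a velocity $(V,-10)$, $3R\leq V\lesssim R$, and moves in the \emph{corridor} $|y+10t|\lesssim Y$. It is produced by its own \emph{ladder}, which we now describe.

Define speeds $0=V_0<V_1<\dots\leq V$ as follows. While $V_m<1$, let $V_{m+1}=V_m+c_*/R$, and use type $0$. After that, let $V_{m+1}^2-V_m^2$ be the largest nonzero type not exceeding $\min(c_*V_m/R,V^2-V_m^2)$. When there is none, reach $V$ with at most one step of type $0$. Then \eqref{angles} is solvable at each step. We have $V_{m+1}-V_m\leq c_*/R$, and $V_{m+1}-V_m\gtrsim1/R$ except in the last $O(\log R)$ steps. There are $O(R^2)$ steps, which we group into \emph{bursts} of $\lfloor\mu\rfloor$ consecutive steps.

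Let $C_1$ be a large constant, and take $c_*\ll C_1^{-3}$. The $n$-th \emph{slice} is $|x-3nC_1^3h|\leq C_1^3h$. The center $x(t)$ of the signal is initially at rest at $0$. The $n$-th burst starts when $x(t)$ is at the center of the $n$-th slice, and its steps occur at times $t_m$ spaced by $C_1$. The emitter occupies the slice following the last burst. We fix the starting time so that the signal and the central ray of the pump pass the center of this slice at the same time $t_e$. The ladder has length $O(R^3)$, it lasts for a time $O(\sum_nhR/(n\mu))=O(R^2\log R)$, and
\begin{equation}\label{te}
t_e=-\sqrt2\varrho/V+O(R^2).
\end{equation}

The signal consists of \emph{rows} $|y-y_l|\leq\sigma$, $|x-x(t)|\lesssim h$, where $y_l\in C_1^2\mu\Z$ and $|y_l+10t_e|\leq C_1Y$. Each row has its own initial cell, its own intermediate levels and its own converters. The last level is a single beam, common to all rows. The six cells of the emitter have width $O(Y)$ and cover all rows near the time $t_e$.

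The converter for row $l$ and step $m$ is centered at $(t,y)=(t_m,y_l)$. Its helpers come from three inner amplifiers, placed on their rays at times $t_m-T_i$, with constants $1\ll T_1\ll T_2\ll T_3\ll C_1$. The twelve cells and three helpers involved have width $O(1)$ in $y$ and extend across the slice in $x$. No cell is used twice.

Each reaction has a \emph{box}. For an amplifier or a converter, the box has size $O(\ell)$ or $O(1)$ in $t$ and $y$. It contains all points where two of the pumps, or two of the cells and helpers, meet. At its entrance time these beams are disjoint from each other and from the rows. The box of an emitter is the part of its slice where $|t-t_e|+|y+10t|\lesssim Y$. The signal crosses it in a time $O(\mu)$, which we call the \emph{passage}.

\begin{lemma}\label{geom}
(i) The cells of a train are disjoint, and lie in $|x|\leq L_0$, $|y-ct|\leq\ell_0$. The boxes are disjoint, except that the reactions of one outer amplifier share a box. Each box meets only the beams that react in it, their twins, and possibly the twin of the initial signal of its row.

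(ii) During a ladder, a point of the signal lies in $O(\log R)$ tubes.

(iii) Transfer each emitted pump to generation $j+1$ at the entrance of its amplifier. Then, for $t\leq0$, generation $j$ stays in $r\gtrsim r^*_{j+1}$, and the tubes of different generations are otherwise separated.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{geom}]
(i) The stated inclusion holds because $R^3\ll L_0$ and $\varrho/R\ll\ell_0$. By \eqref{te}, the times $t_e$ of different ladders differ by much more than $Y$. All beams of a ladder, except the emitted pump, cross the corridor with speed at least $10$, within a time $O(Y)$ of $t_e$. So the ladders can be considered separately.

Up to time $0$, a helper drifts in $x$ by $O(\varrho/R^2)\ll h$. So the slices can be considered separately too. In a slice, the cells and helpers attached to $(t_m,y_l)$ follow lines that pass within $O(T_3)$ of this point, with speeds between $1$ and $10^4$. The spacings $C_1$ and $C_1^2\mu$ keep them away from the boxes attached to any other $(t_{m'},y_{l'})$, and keep parallel lines apart. For fixed $(m,l)$ the fifteen velocities are $1$-separated, and $1\ll T_1\ll T_2\ll T_3$ isolates the four boxes.

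(ii) The signal leaves a slice within a time $O(C_1^3R^2/c_*)$. Apart from the last $O(\log R)$ steps, the solution of \eqref{angles} changes by $O(c_*^2/R)$ between consecutive steps of one type. Corresponding helpers therefore drift relative to each other by $O(C_1^3c_*)\ll1$ in this time, and do not meet. The same holds for their twins. There are $O(\log R)$ types.

(iii) The outer pumps of generation $j$ are slower than their trains, and remain at physical distance $\gtrsim r_j^*$ from $O_j$. Cells and helpers remain in $r\geq r_j/2$. The last level of a signal follows its pump in $x$, so it remains at physical distance $\gtrsim r^*_{j+1}$ from $O_{j+1}$ and from the axis. By \eqref{rstar} and \eqref{te}, it leaves the corridor long before generation $j+1$ begins. Every beam of a later generation lies either in the corridor, at or beyond the place of the outer amplifiers, or within $O(r_{j+1})$ of $O_{j+1}$.
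\end{proof}

\subsection{Resonances} Let $I$ be the set of beams of generation $j$, including the emitted pumps, so that $|I|\leq R^5$. Let $e_i$ be the basis vectors of $\Z^I$. For $m\in\Z^I$ put
\begin{equation*}
N(m)=\sum m_i,\qquad P(m)=\sum m_ik_i,\qquad E(m)=\sum m_i|k_i|^2.
\end{equation*}
Each reaction defines a vector of $\Z^I$ on which $N,P,E$ vanish. Let $\MM$ be the group generated by these vectors.

\begin{proposition}\label{nonres}
The carriers of all generations can be chosen within $R^{-90}$ of their nominal values so that all reactions are exact and the following holds. For every $n$ there is $C(n)$ such that, for all large $j$,
\begin{equation*}
\big||P(m)|^2-E(m)\big|\geq R^{-C(n)}
\end{equation*}
whenever $\sum|m_i|\leq n$, $N(m)=1$ and $m\notin\bigcup_i(e_i+\MM)$.
\end{proposition}

The proof is in section \ref{lastsection}. We assign the \emph{degree} $e_i$ to $a_i$ and its derivatives, the degree $-e_i$ to their conjugates, and we add degrees in products.

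\begin{lemma}\label{support}
Suppose that a monomial of degree $m\in e_i+\MM$ does not vanish at some point. Then $m=e_i$, or $m-e_i$ is a multiple of a single reaction whose box contains the point.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{support}]
Write $m-e_i$ as a combination of reactions. Every beam other than $i$ with a nonzero coefficient in $m-e_i$ is present at the point. Suppose that an inner amplifier, converter or emitter occurs in the combination. It has at least three cells, and for each of them the cell or its twin has a nonzero coefficient. At least two of these pairs are present, so the point is in its box. Hence at most one such reaction occurs.

Suppose next that the outer reaction of some cell occurs. Then this cell or its twin is present, or the cell belongs to the reaction just found. By Lemma \ref{geom}(i), no other outer reaction of the same train occurs. So the first two pumps of the train have coefficients of modulus at least $2$. Both are present, and the point is in the box of that outer amplifier. The boxes are disjoint, so the lemma follows.
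\end{proof}

\section{The envelope equations}\label{envelopes}

\subsection{Reduction and notation} We look for a solution of \eqref{scaled} of the form
\begin{equation}\label{ansatz}
v=\sum_{m\in\Z^I/\MM,\ N(m)=1}a_m\,e^{i\Lambda(P(m)\cdot(x,y)-E(m)t/2)},
\end{equation}
where $a_{e_i}=a_i$. On the term of class $m$, the linear operator acts as
\begin{equation*}
\tfrac\Lambda2\big(E(m)-|P(m)|^2\big)+i(\partial_t+P(m)\cdot\nabla)+\Delta/(2\Lambda).
\end{equation*}
Fix $n$. If $m$ is not the class of a beam, we solve for $a_m$ by dividing by the first term, and we iterate this $4n$ times, starting from $0$. By Proposition \ref{nonres}, the divisors exceed $\Lambda^{1/2}$ once $\nu_j$ is large in terms of $n$. The resulting $a_m$ are differential polynomials in the $a_i$ and $\bar a_i$. If each derivative of the $a_i$ costs at most a fixed power of $R$, their equations hold up to $O(\Lambda^{-n})$. It remains to solve
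\begin{equation}\label{env}
i(\partial_t+k_i\cdot\nabla)a_i=\chi\,\partial_{\bar a_i}\mathcal H(a)+\mathcal E_i(a),\qquad i\in I.
\end{equation}
Here $\mathcal H$ is the sum of the monomials of $(q+1)^{-1}|\sum a_i|^{2q+2}$ with degree in $\MM$. Its coefficients are positive, and it contains every reaction because $2q+2\geq8$. The term $\mathcal E_i$ is a sum of $R^{O_n(1)}$ differential monomials with degree in $e_i+\MM$ and coefficients of size $\Lambda^{-1/2}R^{O_n(1)}$.

The part $\mathcal H_0$ of degree zero depends only on the intensities $|a_i|^2$. Let $W_i=\chi\,\partial\mathcal H_0/\partial|a_i|^2$, and let $D_i$ be the derivative along the reference rays. We write $a_i=\alpha_ie^{i\theta_i}A_i$, where $\alpha_i$ is the amplitude, and split \eqref{env} as
\begin{equation}\label{free}
D_i\theta_i=-W_i,\qquad iD_iA_i=F_i.
\end{equation}
The source $F_i$ contains $\mathcal E_i$, the reaction terms, and the terms caused by the difference between $k_i$ and the reference velocity. By Lemma \ref{support}, there are no reaction terms outside the boxes. Inside the boxes we keep certain principal terms out of $F_i$, as described below.

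We write $f=\OO(B)$ if, for all $a,b,c\geq0$,
\begin{equation*}
|\partial_t^a\partial_x^b\partial_y^cf|\leq R^{o(1)}B\,h^{-b}\varsigma^{-c}.
\end{equation*}
Here $\varsigma=\sigma$ on the tubes of the signals and their twins, and $\varsigma=1$ elsewhere. We work for $t\leq-R^{-C_2}$, with $C_2$ fixed in section \ref{approx}. For $t\geq-1$, when all boxes are past, we take $\varsigma=\sigma$ everywhere and allow a further factor $R^{C_2a}$. A function is \emph{negligible} if it is $\OO(R^{-s})$, where $s$ can be made as large as we please by truncating our expansions late enough.

Integration along rays for a time $T\geq1$ maps $\OO(B)$ to $\OO(TB)$. For a signal this follows by differentiating under the integral. For any other beam it holds if we start at a time when its tube does not meet those of the signals. Indeed, we commute with $\partial_t$ and $\partial_x$, and recover $\partial_y$ from the equation. For $t\geq-1$ we commute with $\partial_x$ and $\partial_y$ instead.

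Fix $0\leq\varphi\in C_0^\infty((-1,1))$ with $\varphi(0)=1$. An envelope is \emph{flat} if it is a product of smooth cutoffs at the scales of its tube, is constant along rays, and equals $1$ on a large neighborhood of the central part of the box. In an amplifier or converter, the \emph{ideal solution} has the envelopes specified below, and phases that solve the first equation in \eqref{free}. In computing it we omit the intensities of the signals and of the outputs of the amplifier in question, and we give every other twin the intensity of its partner. We place the center of the box at the origin.

\subsection{Amplifiers} In the ideal solution the first two pumps are flat, and the third is $\varphi((y-p_3t)/\ell)$ times a flat cutoff in $x$. The outputs are supported in $|y-ct|\leq\ell$, where all cutoffs in $x$ equal $1$. Let $(A,\theta)$ and $(\tilde A,\tilde\theta)$ belong to an output and its twin. We normalize $\tilde\theta$ by requiring that
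\begin{equation*}
\psi=3\theta_{p_1}-2\theta_{p_2}+\theta_{p_3}-\theta-\tilde\theta
\end{equation*}
vanish at $t=0$. Then $\psi$ is determined inside the box, however large $\theta$ is. In the box, $\mathcal H$ depends on the pair only through its two intensities and the product $a\tilde a$. So the equations have the form
\begin{equation}\label{ampeq}
iDA=\lambda_1A+g\overline{\tilde A}+F,\qquad iD\tilde A=\lambda_2\tilde A+g\bar A+\tilde F,
\end{equation}
with $\lambda_1,\lambda_2$ real.

The ideal phases of the pumps vanish at $t=0$, except for a linear phase in the third pump. Where the outputs meet that pump, the ideal $W_i$ are constant up to $O(\Gamma^{-3}/\ell)$. We choose the linear phase to cancel the constant part of $D\psi$, so that $|\psi|\lesssim\Gamma^{-3}$ there. In the whole box $\psi=\OO(1)$. The ideal coefficients are $\lambda_1=\lambda_2=0$ and $g^0=\OO(1/\ell)$, and along every output ray
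\begin{equation*}
\int|g^0-g_*|\,dt\lesssim\Gamma^{-2},\qquad\int g_*\,dt\approx\Gamma,
\end{equation*}
where $g_*$ is a positive multiple of $\varphi((y-p_3t)/\ell)$. Let $\varpi=\exp(-\int_t^\infty g_*)$, the integral being taken along rays. This weight is negligible at the entrance, and equals $1$ after the box.

\begin{lemma}\label{amplem}
Let $g-g^0,\lambda_1,\lambda_2=\OO(R^{-\eps/2}/\ell)$ and $F,\tilde F=\OO(\eta\varpi/\ell)$, with $\eta\leq1$. Prescribe $A=\OO(1)$ at the exit and $\tilde A=0$ at the entrance. Then \eqref{ampeq} has a solution $A,\tilde A=\OO(\varpi)$, Lipschitz in the data with constant $\OO(1)$ when time is measured in units of $\ell$. At the exit, $|\tilde A|^2=|A|^2+\OO(\eta)$ up to a negligible term.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{amplem}]
Put $\overline{\tilde A}=izA+\zeta$, with $z=\zeta=0$ at the entrance. It suffices to solve
\begin{equation*}
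\begin{split}
Dz&=\bar g-gz^2+i(\lambda_1+\lambda_2)z,\\
D\zeta&=(i\lambda_2-gz)\zeta-zF+i\overline{\tilde F},\qquad DA=(gz-i\lambda_1)A-ig\zeta-iF.
\end{split}
\end{equation*}
Comparison with the case $g=g_*$, $\lambda_i=0$ gives $z=\tanh(\int_{-\infty}^tg_*)+O(\Gamma^{-2})$. Hence $|\exp\int_t^{t'}gz|\approx\varpi(t')/\varpi(t)$. We integrate $\zeta$ forward and $A$ backward. These are the stable directions, also for the linearized equation of $z$. The bounds for the solution, its derivatives and differences follow by induction, with a loss of powers of $\Gamma$. Finally, $D(|A|^2-|\tilde A|^2)=2\operatorname{Im}(\bar AF-\overline{\tilde A}\tilde F)$.
\end{proof}

We cut off $A$ and $\tilde A$ near the entrance, with a negligible error. The reaction also forces the third pump wherever the other four beams meet. We include the corresponding rays in its tube, which widens it by a bounded factor.

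\subsection{Converters} In the ideal solution we take $\chi=1$. The first helper is $\varphi(t-y/c_1)$ times a flat cutoff in $x$, and the other five beams are flat. Let $\psi=\theta_4+\theta_5+\theta_6-\theta_1-\theta_2-\theta_3$, and write the two signal levels as $\mu^{-d-2}e^{i\theta}(\Psi_1,e^{i\psi}\Psi_2)$. The function $\mathcal H$ is invariant under a common rotation of the two levels. Hence
\begin{equation}\label{conveq}
iD\Psi=(H+D\theta)\Psi+F,\qquad H=H'+H'',
\end{equation}
with Hermitian matrices $H',H''$. The matrix $H'$ contains $D\psi$ and all terms from $\mathcal H$, and
\begin{equation}\label{Hpp}
H''=\operatorname{diag}\big((V-\dot x)\partial_x\theta,\ (V'-\dot x)\partial_x(\theta+\psi)\big).
\end{equation}
The corresponding terms with $\partial_x\Psi$ belong to $F$. The off-diagonal entries of $H$ are supported in the tube of the first helper.

In the ideal solution these entries equal $\kappa\varphi(t-y/c_1)+\OO(1)$, where
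\begin{equation*}
\kappa\approx R^{-3\eps}M^{1-q}M^{2q-3}=R^{(4q-11)\eps}\geq R^\eps.
\end{equation*}
Near the center the $W_i$ are constant, except for the contribution $\OO(R^{-2\eps})$ of the first helper. The ideal phases vanish at $t=0$, except that of the first helper, which we take to be a quadratic polynomial in $y$. We choose it so that, for $|t|\leq2$, the ideal value $H^0$ of $H'$ is
\begin{equation}\label{LZ}
H^0=\text{scalar}+\kappa\begin{pmatrix}0&\varphi(\tau)\\ \varphi(\tau)&\tau\end{pmatrix}+\OO(1),\qquad\tau=t-y/c_1.
\end{equation}
Call a vector function \emph{polarized} if its second component vanishes before the tube of the first helper and its first component vanishes after it.

\begin{lemma}\label{convlem}
Let $H-H^0=\OO(1)$, with off-diagonal entries supported as above, and let $F=\OO(\eta)$ be polarized, $\eta\leq1$. There is a polarized unit vector $G=\OO(1)$, depending only on $H$, with the following property. Suppose that
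\begin{equation}\label{phase}
D\theta=-G^*HG+iG^*DG.
\end{equation}
Then, for any prescribed $\Psi_2=\OO(1)$ at the exit, \eqref{conveq} has a polarized solution $\Psi=\OO(1)$, up to a negligible error. The entrance value of $\Psi_1$ differs from the exit value of $\Psi_2$ by the integral of $iG^*F$ along the ray. The functions $G$ and $\Psi$ are Lipschitz in the data with constant $\OO(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{convlem}]
By \eqref{LZ}, the eigenvalues of $H$ differ by $\gtrsim\kappa$ for $|t|\leq2$, and the upper eigenvector turns from $(1,0)$ to $(0,1)$. Conjugate $iD-H$ by the unitary matrix that diagonalizes $H$. This leaves off-diagonal terms $\OO(1)$. Diagonalize again, by a unitary matrix close to the identity with positive diagonal, and repeat. Each step gains a factor $\kappa^{-1}$, and is trivial outside the tube of the helper.

Let $G$ and $G^\perp$ be the columns of the resulting matrix, extended by constants, and write $\Psi=AG+BG^\perp$. Up to negligible terms, \eqref{phase} gives $iDA=G^*F$ and $(iD+\lambda)B=(G^\perp)^*F$, with $|\lambda|\gtrsim\kappa$. We integrate the first equation and solve the second by a truncated series in $\lambda^{-1}D$. The series is local, so $B$ is supported in the tube of the helper.
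\end{proof}

After the converter, the phase of the signal is $\theta+\psi$. Near both ends of the box, \eqref{phase} agrees with \eqref{free}.

\subsection{Emitters} At the start of the passage the six cells have phase zero, and five of them are flat. The signal then has the envelope
\begin{equation*}
A_s^0=f\big((x-x(t))/h\big)\sum_l\varphi\big((y-y_l)/\sigma\big),
\end{equation*}
where the cutoff $f$ equals $1$ on a neighborhood of the support of the emitted pump. The incoming envelope $B$ of the control, extended as a constant along its rays, is an unknown.

Let $(A_*,\theta_*)$ belong to the emitted pump. We normalize the phase $\theta_s$ of the signal by requiring that $\psi=\theta_s-\theta_*+\theta_4+\theta_5+\theta_6-\theta_1-\theta_2-\theta_3$ vanish at $t=t_e$. We keep one principal term and write
\begin{equation}\label{emiteq}
iD_*A_*=c\,\sigma^{-1}A_s^0B+F_*,
\end{equation}
where $c\approx1$ is a constant. From the passage on, the tube of the signal includes the gaps between the rows, where the reaction forces it weakly. Let $\mathcal TB$ be the integral of $c\,\sigma^{-1}A_s^0B$ along the rays of the pump.

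\begin{lemma}\label{emitlem}
Let $z=\OO(1)$ be constant along the rays of the pump, and supported where $f=1$, at distance $\gtrsim Y$ inside the extreme rows. There is $B=\OO(1)$, linear in $z$, such that $\mathcal TB-z$ is negligible.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{emitlem}]
Use a partition of unity to write $z=\sum z_l$, where $z_l$ is supported within one row spacing of $y_l$ at time $t_e$. A ray of the control is in the $x$-range of the signal for a time $O(\mu)$, with a constant independent of $C_1$. So it meets at most one row. We can therefore define $B=\mathcal Sz$ by prescribing $B=c'z_l$ on each plane $y=y_l$ within that range, where $c'=10/(c\int\varphi)$.

The rows have width $\sigma$, while $B$ is smooth at unit scale in $y$. Taylor's formula gives $\mathcal{TS}z=z+\OO(\sigma)$, and a truncated Neumann series completes the proof. Each iteration enlarges the support by $o(h)$ in $x$ and $o(Y)$ in $y$, which is harmless.
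\end{proof}

\section{Approximate solutions}\label{approx}

\subsection{One generation} We impose the following conditions. Outer pumps, both incoming and emitted, take their ideal values at the entrance of their amplifiers. Cells used in inner amplifiers or converters take their ideal values at the entrance of those boxes. Helpers take their ideal values at the entrance of their converters. The conditions on twins and in emitters were given in section \ref{envelopes}. Finally, each emitted pump must vanish before its passage.

\begin{lemma}\label{onegen}
Fix $n$, and let $\nu_j$ be large in terms of $n$. The system \eqref{env} with these conditions can be solved up to negligible errors, with $A_i=\OO(1)$ and $\theta_i=\OO(R^7)$, uniformly in $\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{onegen}]
We iterate on the \emph{data} $(g,\lambda_1,\lambda_2,H',H'',F)$, starting from the ideal coefficients and $H''=0$, $F=0$.

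Given the data, we first use Lemma \ref{emitlem} to choose each control so that the emitted pump, integrated backward, is negligible before the passage. We cut it off there. We obtain all other envelopes by integration from their prescribed values, using Lemmas \ref{amplem} and \ref{convlem} in the boxes. In particular, each signal is integrated backward through its ladder and then through its outer amplifier. Next we compute the phases from the new envelopes, by \eqref{free} and \eqref{phase}. In \eqref{phase} we keep $G$ and $H''$ but use the new value of $H'$, so that the phases are smooth across the boundaries of the boxes. The new envelopes and phases define new data.

We claim that if the data obey the first column of bounds below, in the sense of $\OO$, then the new data obey the second. For outputs and twins in their amplifier, the bounds on $F$ carry the additional factor $\varpi$. The constant $C$ depends only on $p$.

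\begin{center}
\begin{tabular}{cl|l|l}
&Quantity&Assumed&Obtained\\ \hline
1&$g-g^0$, $\lambda_1$, $\lambda_2$&$R^{-\eps/2}/\ell$&$R^{-\eps}/\ell$\\
2&$F$, pumps in an amplifier&$R^{-\eps}/\ell$&$R^{-2\eps}/\ell$\\
3&$F$, helper and twin before the converter&$R^{-1/2}$&$R^{C\eps-1}$\\
4&$H'-H^0$, $H''$&$1$&$R^{C\eps}\mu^{-1/2}$\\
5&$F$, signal in a converter&$R^{-2}\mu^{-1/2}$&$R^{-2}\mu^{-1}$\\
6&$F$, other reacting beams in a converter&$\mu^{-2}$&$R^{C\eps}\mu^{-10}$\\
7&$F$, emitted pump during the passage&$\mu^{-2}$&$R^\eps\mu^{-4}$\\
8&$F$, other reacting beams during the passage&$\mu^{-5}$&$\mu^{-10}$\\
9&$F$, in all other cases&$R^{-50}$&$R^{-80}$
\end{tabular}
\end{center}

(I) Envelopes. A signal passes through $O(R^2)$ converters. By Lemma \ref{convlem} and line 5, its envelope changes by a total of $\OO(\mu^{-1/2})$. Every other beam takes part in reactions in at most two boxes, and lives for a time at most $R^5$. Hence $A_i=\OO(1)$. Helpers of the same step in different rows move in parallel, so at most $\mu R^{o(1)}$ tubes overlap anywhere. Thus $W_i=\OO(R)$ and $\theta_i=\OO(R^7)$.

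(II) The emitter. We show that $\psi=\OO(\mu^{-4})$ during the passage. There all $W_i$ are $\OO(\mu^{-2qd})=\OO(\mu^{-18})$, and $D_s=D_*+10\partial_y$. So it suffices to prove
\begin{equation}\label{dy}
\partial_y\theta_*=\OO(\mu^{-5}).
\end{equation}
The phase $\theta_*$ is the integral of $W_*$ up to the next amplifier, plus an ideal phase that varies at scale $Y$ in $y$. Write $W_*=W'+W''$, where $W'$ is computed from the prescribed intensities of the emitted pumps alone. These vary at scale $Y$ in $y$. By \eqref{rstar},
\begin{equation*}
\int W'\,dt=\OO\Big(\frac{\varrho}{\mu R}\cdot\frac{r^*_{j+1}}{r_j}\Big)=\OO(R^2\mu^{-14}),\qquad\partial_y\int W'\,dt=\OO(\mu^{-14}).
\end{equation*}
The term $W''$ is $\OO(\mu^{-18})$ during the time $O(Y)$ in which the signal is still in the corridor, and $\OO(R^{-30})$ afterwards. After the passage, line 9 shows that the intensity of the signal is almost constant along $D_s$, so that $D_sW''=\OO(\mu^{-18}/Y)$. Therefore
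\begin{equation*}
10\int\partial_yW''\,dt=\int(D_s-D_*)W''\,dt=\OO(\mu^{-17}).
\end{equation*}
This proves \eqref{dy}, and shows also that $\theta_*=\OO(R^2)$.

By line 8, the signal and the cells stay within $\OO(\mu^{-4})$ of their incoming values. The intensities of the signal and the control, and the variation of $\chi$, change the coefficient in \eqref{emiteq} by a relative amount $\OO(\mu^{-4})$. This gives line 7. The reaction terms of the other seven beams contain the emitted pump as a factor, and line 8 follows from the amplitudes.

(III) The converters. A ladder lasts for a time $O(R^2\log R)$, and along it $W_s=\OO(R^{C\eps})$ by Lemma \ref{geom}(ii). Each converter adds $\OO(R^{C\eps})$ to the phase. With step (II), this gives $\theta=\OO(R^{2+C\eps})$ throughout the ladder. Since $|V-\dot x|+|V'-\dot x|\lesssim1/R$,
\begin{equation*}
H''=\OO\Big(\frac{R^{2+C\eps}}{Rh}\Big)=\OO(R^{C\eps}/\mu),\qquad(V-\dot x)\partial_x\Psi=\OO(R^{-2}/\mu),
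\end{equation*}
and likewise with $V'$. This gives line 5 and the second part of line 4.

The cells and helpers start from their ideal values and change by $\OO(\mu^{-2})$. By the last statement of Lemma \ref{amplem}, their twins have the ideal normalized intensities up to $\OO(R^{-1/2})$. Also $\chi=1+\OO(\mu^{-1/2})$. This gives the rest of line 4. The reaction terms of the cells and helpers contain two signal factors, which gives line 6. They contain both levels, so the tube of the first helper does not grow. The new source of the signal is polarized by Lemma \ref{support}.

(IV) The amplifiers and the remaining terms. The reaction terms of the pumps are at least quadratic in the outputs and twins. Line 2 therefore follows from \eqref{gain}, and line 1 follows by integrating the assumed line 2. The phases of a helper and its twin are $\OO(R^{C\eps})$ before the converter, since they are normalized a bounded time away. Their carriers are within $O(1/R)$ of the reference velocity, which gives line 3.

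All other velocity differences are at most $R^{-90}$. By Lemma \ref{support}, the only phase factors left in $e^{-i\theta_i}\mathcal E_i$ are powers of $e^{i\psi}$ in amplifiers and in the passages, and these are $\OO(1)$. So $\mathcal E_i$ contributes $\OO(\Lambda^{-1/2}R^{O_n(1)})$, which gives line 9. In an amplifier, each source term of an output or twin contains a member of that pair, and hence the factor $\varpi$. The claim is proved.

(V) Convergence. Steps (I)--(IV) use only products, integrations along rays, and the Lipschitz maps of section \ref{envelopes}. They apply in the same way to differences. If two sets of data differ by $R^{-s}$ times the assumed bounds, then the new data differ by $R^{-s}$ times the obtained bounds, up to negligible terms. Since $\eps\ll\delta$, each iteration gains $R^{-\eps/2}$. After finitely many iterations, consecutive data differ by a negligible amount, and so the errors in \eqref{env} are negligible.
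\end{proof}

\subsection{Proof of Proposition \ref{KeyProp}} Insert the envelopes of Lemma \ref{onegen} in \eqref{ansatz}, and return to the original variables. Recall that $K_j=\Lambda_j^{4/\delta}=R_j^{4\nu_j/\delta}$. For any given $n$, we obtain a function $U_j$ whose error is at most $K_j^{-n}$ in $H^n(\R^d)$, and which satisfies $\|U_j\|_{H^l}\leq K_j^{C(l+1)}$ for $l\leq n$. This requires only that $\nu_j$ be large in terms of $n$, and that $j$ and $R_j$ be large in terms of $n$ and an upper bound for $\nu_j$. If $\nu_j$ grows slowly enough, we can therefore take $n=n_j\to\infty$. For fixed $j$, all higher norms are bounded uniformly in $\beta$.

An emitted pump is defined in two generations near the entrance of its amplifier. It is alone there, and its two versions agree at the entrance time. By Gronwall's inequality in $L^2$ over one time unit of generation $j+1$, and interpolation, they differ by at most $K_j^{-cn_j}$ in $H^{cn_j}$. We join them by a cutoff in time.

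We next continue generation $j$ from the scaled time $-R^{-C_2}$ to $0$. At that time $\|\widehat v\|_{L^1(\R^2)}\leq R^C$ and $\|v\|_{H^l}\lesssim_{l,n}R^C(R\Lambda)^l$, with $C$ independent of $n$ and $C_2$. Cut off the coefficients of \eqref{scaled} outside a neighborhood of the support of $v$. If $C_2$ is large, a contraction argument in the Wiener algebra gives an exact solution up to time $0$, with the same bounds. We cut it off at unit distance from the support. By Lemma \ref{local}, the resulting error is $O_{l,m,n}(R^C(R\Lambda)^l(R\,t')^m)$ in $H^l$ for every $m$, where $t'$ is the elapsed time.

This error must also be made to vanish at time $0$. Let $v^0$ be the value at time $0$ of the truncated solution. Solve the equation exactly backward from $v^0$, and cut off at unit distance from the support of $v^0$. By Lemma \ref{local}, the error is now $O_{l,m,n}(R^C(R\Lambda)^l(R|t|)^m)$ for every $m$. The two continuations differ by a negligible amount, and we join them by a cutoff on $[-R^{-C_2},-R^{-C_2}/2]$.

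Before the end of this last cutoff, the physical time satisfies $|t|\geq K_j^{-3}$. After replacing $n_j$ by a smaller sequence that still tends to infinity, the error $f_j$ of generation $j$ therefore satisfies, in the original variables,
\begin{equation*}
\|f_j(t)\|_{H^{n_j}}\leq2^{-j}|t|^{n_j},\qquad\|f_j(t)\|_{H^l}\lesssim_{j,l,m}|t|^m\quad\text{for all }l,m,
\end{equation*}
uniformly in $\beta$.

Let $U=\sum_{j\geq j_1}U_j$, with $j_1$ large, starting just after the outer amplifiers of generation $j_1$. By Lemma \ref{geom}(iii) its error is $\sum f_j$. Generation $j$ is present only when $|t|\leq K_j^{-1}$, so \eqref{Ubounds} follows. Finally, at the converters of generation $j$ we have $\|U\|_{L^\infty}\gtrsim(K_j/w_j)^{1/(2q)}\to\infty$. \qed

\section{Proof of the main theorem}\label{proofthm}

We replace $U(t)$ by $\overline{U(-t)}$, so that the singularity occurs as $t\downarrow0$. In this section $x\in\R^d$, and $C$ depends only on $d$, $p$ and $C_0$. The linearization of $\NN$ at $U$ is
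\begin{equation*}
\NN'(U)w=|U|^{2q}w+2q|U|^{2q-2}U\,\Re(\bar Uw).
\end{equation*}
The first term is a real potential and does not change the $L^2$ norm. The fast waves will cancel the low-frequency part of the second.

Fix $D\gg C$, and let $\tau_j=2^{-j}$ and $\vartheta_j(t)=\vartheta(t/\tau_j)$. The index $j$ now labels dyadic time intervals. Take a nondecreasing sequence $\kappa_j\to\infty$ with $\kappa_j\geq D^4$ and $\kappa_{4j}^2\leq\kappa_j^2+1$. For $j\geq j_0$ set
\begin{equation*}
\lambda_j=\tau_j^{-D},\qquad k_j=\tau_j^{-\kappa_j},\qquad\beta_j=k_j^{-\kappa_j},
\end{equation*}
and let $\beta_j=0$ for $j<j_0$. The function $\beta$ in \eqref{beta} is nondecreasing for small $t$, and equals $t^{\kappa_j^2+O(1)}$ for $t\approx\tau_j$.

Some constants below depend on $\kappa_j$, through the number of derivatives or iterations used. They do not otherwise depend on $\beta$, because of the uniformity in Proposition \ref{KeyProp}. We let $\kappa_j$ grow so slowly, and take $j_0$ so large, that these constants are at most $\tau_j^{-1}$.

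We work on $(0,t_1]$, with $t_1$ small. Call $f$ \emph{acceptable} if $\|f(t)\|_{H^l}\lesssim_{l,n}t^n$ for all $l,n$, and $f=f_1+f_2$ with
\begin{equation*}
\|f_1(t)\|_{L^2}+\|\langle x\rangle f_2(t)\|_{H^{-1/2}}\lesssim\beta(t)t^{3D^2/2}.
\end{equation*}
The error in \eqref{Ubounds} is acceptable.

Let $\mathcal C$ be the set of real $\phi\in C([0,t_1]:L^2)$, supported in the unit ball, such that $\|\phi(t)\|_{L^2}\leq\beta(t)t^{D^2}$. Define $\Pi_j\phi$ as follows. Periodize $\phi$ with period $2\pi/\tau_j$, apply a smooth even Fourier cutoff to $|\xi|\leq\lambda_j$, and convolve in time with a smooth probability density adapted to $[0,\lambda_j^{-4}]$. Thus
\begin{equation*}
\Pi_j\phi=\sum_{\xi\in\Xi_j}\phi_\xi(t)e^{i\xi\cdot x},\qquad|\Xi_j|\leq\tau_j^{-CD}.
\end{equation*}
Let $\Pi=\sum_j\vartheta_j^2\Pi_j$. This operator uses only the past values of $\phi$.

\begin{lemma}\label{gas}
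For every $\phi\in\mathcal C$ there is a function $\UU$ such that
\begin{equation*}
(i\partial_t+\Delta/2)\UU-\NN(\UU)=2q|U|^{2q-2}U\,\Pi\phi+f,
\end{equation*}
with $f$ acceptable. The difference $\UU-U$ is bounded in every $H^l$, and is $O(t^n)$ on the unit ball for every $n$. The bounds are uniform in $\phi$. On compact subintervals of $(0,t_1]$, the functions $\UU$ and $f$ depend continuously on $\phi$.
\end{lemma}

We first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{Main1}]
Fix $t_2\in(0,t_1)$. Given $\phi\in\mathcal C$, let $w=0$ for $t\leq t_2$, and for $t\geq t_2$ solve
\begin{equation}\label{weq}
(i\partial_t+\Delta/2)w=\NN(\UU+w)-\NN(\UU)-2q|U|^{2q-2}U\,\Pi\Re(\bar Uw)-f.
\end{equation}
This problem is locally well-posed in $H^l$, $l>d/2$. As long as $\|w(t)\|_{L^\infty}\leq t^D$, its right-hand side is
\begin{equation*}
|U|^{2q}w+2q|U|^{2q-2}U\,(1-\Pi)\Re(\bar Uw)+O(|w|)-f.
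\end{equation*}

Let $m(t)=\sup_{t'\leq t}\|w(t')\|_{L^2}$. The equation bounds $\partial_t\Re(\bar Uw)$ in $H^{-2}$ by $t^{-C}(m(t)+\beta(t)t^{3D^2/2})$. By the definition of $\Pi$, the second term above is therefore bounded in $H^{-1/2}$ by $t^{D/2-C}(m(t)+\beta(t)t^{3D^2/2})$. It is supported in the unit ball.

We apply \eqref{kato} to this term and to $f_2$, and subtract their Duhamel integrals from $w$. The rest is estimated by the $L^2$ identity for the real potential $|U|^{2q}$. This gives
\begin{equation*}
m(t)\lesssim t^{D/2-C}m(t)+t\,m(t)+\beta(t)t^{3D^2/2-C},\qquad\text{hence}\quad m(t)\lesssim\beta(t)t^{3D^2/2-C}.
\end{equation*}

For higher norms, note that the terms of \eqref{weq} that contain a factor $U$ are supported in the unit ball. They are bounded in $H^{l-1/2}$ by $t^{-O_l(1)}\sup_{t'\leq t}\|w\|_{H^{l-1/2}}$. The remaining terms, apart from $f$, are $O_l(\|w\|_{H^l})$ in $H^l$. By \eqref{kato}, Gronwall's inequality and induction on $2l$, we obtain $\|w(t)\|_{H^l}\lesssim_{l,n}t^n$, uniformly in $\phi$ and $t_2$. For small $t_1$ this closes the bootstrap.

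Consequently $\phi\mapsto\Re(\bar Uw)$ is a continuous compact map of $\mathcal C$ into itself. By Schauder's theorem it has a fixed point. For this $\phi$, the function $u=\UU+w$ solves $(i\partial_t+\Delta/2)u=\NN(u)$ exactly on $[t_2,t_1]$, and $u-U$ is bounded in every $H^l$ independently of $t_2$.

Let $t_2\to0$ along a subsequence. We obtain a smooth solution on $(0,t_1]$ such that $u-U$ is bounded in every $H^l$. Since $U$ is unbounded as $t\downarrow0$, so is $u$. Reversing time proves the theorem.
\end{proof}

\subsection{Proof of Lemma \ref{gas}} (I) The fast waves. For $\xi\in\Xi_j$ choose a vector $\mathbf k_\xi\perp\xi$. We take the lengths $|\mathbf k_\xi|$ in $[k_j,2k_j]$ and $k_j^{2/3}$-separated. Define $\eta_j>0$ by $q(q+1)|\Xi_j|\eta_j^2=\beta_j$. Let $B_j$ be the free solution with data
\begin{equation*}
B_j(0,x)=\sum_{\xi\in\Xi_j}e^{i\mathbf k_\xi\cdot x}\,\vartheta_j(s)\,\zeta\Big(\frac{x^\perp}{k_j^{1/2}}\Big)\Big[\eta_j-\frac{\phi_\xi(s)e^{i\xi\cdot x+i|\xi|^2s/2}}{(q+1)\eta_j}\Big].
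\end{equation*}
In each summand $s=-\mathbf k_\xi\cdot x/|\mathbf k_\xi|^2$, the vector $x^\perp$ is the component of $x$ orthogonal to $\mathbf k_\xi$, and $\zeta$ is a cutoff equal to $1$ near $0$.

This is a sum of beams with carriers $\mathbf k_\xi$ and $\mathbf k_\xi+\xi$, whose envelopes vary at scales at least $k_j^{1/2}$. The envelopes are transported, up to an error $O(\beta_j^{1/2}k_j^{-1/2})$ in $L^\infty$. Transport replaces $s$ by $s+t$, which is $t+O(k_j^{-2/3})$ for $|x|\leq k_j^{1/3}$. On this ball, therefore,
\begin{equation}\label{density}
q(q+1)|B_j|^2=\vartheta_j^2\,(\beta_j-2q\Pi_j\phi)+O(\beta_j\tau_j^{2D^2-CD})+\text{oscillatory terms}.
\end{equation}
The oscillatory terms are the products of beams with different $\xi$. Their frequencies are $\gtrsim k_j^{2/3}$.

Let $Z_j$ solve $(i\partial_t+\Delta/2)Z=\NN(Z)+\beta|Z|^{2q-2}Z$ with the same data. By small-data theory, for $t\leq1$,
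\begin{equation*}
\|Z_j\|_{H^l}\lesssim_l\beta_j^{1/2}k_j^{l+d},\qquad\|Z_j-B_j\|_{H^l}\lesssim_l\beta_j^2k_j^l.
\end{equation*}

(II) Waiting and active waves. Let $t_j^-=\tau_j^{1+1/\kappa_j^2}$ and $t_j^+=\tau_j^{2/5}$. We say that $j$ is \emph{waiting} if $t\leq t_j^-$, and \emph{active} if $t_j^-<t\leq2t_j^+$.

The data of $Z_j$ are supported in a shell $|x|\approx k_j\tau_j$. These shells are far from each other and from the unit ball. For $t\leq2t_j^-$ we have $t/\tau_j\lesssim t^{1/(\kappa_j^2+1)}$. By Lemma \ref{local}, we may multiply $Z_j$ by a cutoff to a slightly larger shell while it is waiting, and remove this cutoff by time $2t_j^-$. The error is acceptable.

For active $j$ we have $\beta_j\leq\tau_j^{-C}\beta(t)$, so $Z_j$ can be replaced by $B_j$ in the equation. At $t\approx t_j^+$ we have $\beta(t)=\beta_j^{2/5}\tau_j^{O(1)}$. Hence $Z_j$ can be switched off on $[t_j^+,2t_j^+]$, again with an acceptable error.

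(III) Linear terms. For active $j$ let $\mathcal L_j=\NN'(U+\sum_{i\leq j/4}Z_i)$. All indices in this sum are waiting. The coefficients of $\mathcal L_j$, multiplied by $\langle x\rangle$, have $l$-th derivatives $O_l(\tau_j^{-C}k_j^{l/3})$ in $L^2\cap L^\infty$. Their norms in the Wiener algebra are at most $\tau_j^{-C}$. Define
\begin{equation*}
z_{j,0}=B_j,\qquad z_{j,n+1}=-i\int_{t_j^-}^te^{i(t-t')\Delta/2}\mathcal L_jz_{j,n}\,dt',\qquad z_j=\sum_{1\leq n\leq4\kappa_j}z_{j,n}.
\end{equation*}
Consider functions that are $O_s(k_j^s)$ in $H^s$ for every $s\in\R$. Since $k_j^{1/3}\ll k_j$, multiplication by the coefficients preserves this class, at the cost of a factor $\tau_j^{-C}$. By \eqref{kato}, for $n\geq1$,
\begin{equation*}
\|z_{j,n}\|_{H^s}\lesssim_{s,n}\beta_j^{1/2}\tau_j^{-CD-Cn}k_j^{s-n/2},\qquad\|z_{j,n}\|_{L^\infty}\lesssim\beta_j^{1/2}\tau_j^{-CD-Cn}.
\end{equation*}
The second bound comes from the Wiener algebra. It follows that
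\begin{equation}\label{zj}
\|z_j\|_{L^2\cap L^4}\leq\beta_j^{1/2}k_j^{-1/5},\qquad\|B_j+z_j\|_{L^2\cap L^\infty}\leq\beta(t)^{2/5},
\end{equation}
and that $B_j+z_j$ solves $(i\partial_t+\Delta/2)z=\mathcal L_jz$ with an acceptable error. The waiting waves with $i>j/4$ were omitted from $\mathcal L_j$. They contribute at most $\beta_j^{1/2}\beta_i^3k_j^C\leq\beta_j^{6/5}$, which is acceptable.

(IV) Quadratic terms. Let $\UU=U+\sum_j(Z_j+z_j)$, with the cutoffs of step (II), and with $z_j$ switched off together with $Z_j$. At a given time write $\UU=\widetilde U+b$, where $b$ is the sum of the active terms. There are $O(\log(1/t))$ waiting or active indices. The summands of $\widetilde U$ have disjoint supports, so $\widetilde U$ solves the equation in \eqref{Ubounds} with an acceptable error.

Expand $\NN(\widetilde U+b)$ in $b$. The linear terms were treated in step (III). The terms of order three or more, and the quadratic terms that contain some $z_j$, are acceptable by \eqref{zj}. A waiting wave whose shell meets $|x|\geq1/t$ has size at most $t^{D^3}$. So its quadratic terms and its $\beta$ term are acceptable, and we may restrict to $|x|\leq1/t$.

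There the terms $b^2$ and $\bar b^2$, the products of different $B_j$, and the oscillatory terms in \eqref{density} all have frequency $\gtrsim k_j^{2/3}$, where $j$ is the smaller index involved. They are acceptable in the $H^{-1/2}$ sense. The coefficient of $|b|^2$ is $q(q+1)|\widetilde U|^{2q-2}\widetilde U$. By \eqref{density}, the error of $\UU$ is therefore
\begin{equation*}
\big[\beta-(\beta-2q\Pi\phi)\big]|\widetilde U|^{2q-2}\widetilde U=2q|\widetilde U|^{2q-2}\widetilde U\,\Pi\phi,
\end{equation*}
up to acceptable terms. On $2\leq|x|\leq1/t$ the function $\Pi\phi$ gains any fixed power of $\lambda_j^{-1}$, since the Fourier cutoff is smooth. So we may replace $\widetilde U$ by $U$.

For fixed $l$, the $H^l$ norms of the terms involving an active index $j$ are $O_l(\beta_j^{1/3}k_j^{l+C})$. Since $\kappa_j\to\infty$, they decay faster than any power of $t$. This gives the remaining bounds. Continuity in $\phi$ is clear from the construction. \qed

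\section{Proof of Proposition \ref{nonres}}\label{lastsection}

\subsection{Parameters} We first choose an exact configuration. Give the outer pumps and the intermediate signal levels their nominal values. In every inner amplifier call the three pumps a \emph{triple}, and in every emitter do the same with $k_4,k_5,k_6$. On the circle \eqref{amp}, give the third cell of each triple the angle $-\pi/4$, and give every other cell the angle $\pi/4$.

In an emitter, define the last signal level by the momentum relation. The energy relation is then restored by changing one angle of the triple by $O(1/R)$. Finally, determine the helpers on their circles from a small perturbation of \eqref{angles}.

We now perturb this configuration. The beams are added one group at a time, and the groups are of three kinds.
\begin{enumerate}
\item[(A)] A carrier is a free vector.
\item[(B)] A pair $k,\tilde k$ is subject to a reaction $e_k+e_{\tilde k}-m_0$, where $m_0$ involves earlier beams. Then $k,\tilde k=c\pm z$, where $2c=P(m_0)$ and $|z|=\rho>0$ are given. The angle of $z$ is free.
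\item[(C)] Three cells $k_i=c_i+z_i$ and their twins are as in (B). A further carrier $k$ is determined by a reaction $e_k-\sum r_ie_{k_i}-m_0$. Two angles are free, and the energy relation determines the third.
\end{enumerate}

The order is as follows. First come the outer pumps, the intermediate signal levels and the first helper of each converter, of kind (A). Then come the cells outside the triples, of kind (B). Next come the triples of the emitters, of kind (C), where $k$ is the last signal level and $r=(-1,-1,-1)$. The two other helpers of each converter follow, of kind (B). Last come the triples of the inner amplifiers, of kind (C), where $k$ is the twin of the helper and $r=(3,-2,1)$.

In (C), the derivative of the energy relation in the $i$-th angle is $2r_i(k-c_i)\cdot\dot z_i$. At the chosen angles its modulus is comparable to $|k-c_i||z_i|$. So the relation defines a connected analytic surface, on which any two angles vary independently over arcs of fixed length. At the base point, $k$ is a local coordinate on this surface. To see this, note that $\dot z_1$ and $\dot z_2$ are nearly parallel, $\dot z_3$ is transversal to them, and the $c_i$ are close to distinct points of the $y$-axis.

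Choose the free parameters independently and uniformly within $R^{-400}$ of their base values, in the units of their own generation. All carriers then lie within $R^{-90}$ of their nominal values. Each is an algebraic function of a bounded number of parameters.

\subsection{Absence of other resonances} Put $\Phi(m)=|P(m)|^2-E(m)$.

\begin{lemma}\label{generic}
Fix $n$, and let $R$ be large. Almost surely:

(i) if $P(m)=0$, then $m\in\MM$;

(ii) if $\sum|m_i|\leq n$, $N(m)=1$ and $\Phi(m)=0$, then $m\in e_i+\MM$ for some $i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{generic}]
Modulo $\MM$ we eliminate $\tilde k$ in (B), and $k$ and the three twins in (C). This increases the size of $m$ by a bounded factor. Suppose that the result is nonzero. Consider the last group that occurs in it, condition on the earlier groups, and let $m'$ be the part of $m$ that involves them. In cases (A) and (B) we have $m=m'+ae_k$, with $a\neq0$. In case (C) we have $m=m'+\sum r_ia_ie_{k_i}$, with rational $a_i$ that are not all zero.

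(i) In cases (A) and (B), $P(m)$ is clearly not constant. If it were constant in case (C), the vector $a_i\dot z_i/((k-c_i)\cdot\dot z_i)$ would be independent of $i$. Since $\dot z_1$ and $\dot z_3$ are transversal, all $a_i$ would vanish. So $P(m)\neq0$ almost surely.

(ii) By analyticity it suffices to examine when $\Phi(m)$ vanishes identically in the parameters of the last group.

{\bf Case A.} We have $\Phi=(a^2-a)|k|^2+2aP(m')\cdot k+\text{const}$. Hence $a=1$ and $P(m')=0$. By (i), $m\in e_k+\MM$.

{\bf Case B.} We have $\Phi=2a(P(m')+(a-1)c)\cdot z+\text{const}$. By (i), $2m'+(a-1)m_0\in\MM$. Thus $E(m')=(1-a)(|c|^2+\rho^2)$, and $\Phi=(a^2-1)\rho^2$. So $a=\pm1$. Using (i) again, $m\in e_k+\MM$ or $m\in e_{\tilde k}+\MM$.

{\bf Case C.} At each point of the surface there is a Lagrange multiplier $\lambda$ such that
\begin{equation*}
\dot z_i\cdot\big[a_i(P(m)-c_i)-\lambda(k-c_i)\big]=0,\qquad i=1,2,3.
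\end{equation*}
The vectors $P(m)$ and $k$ vary by only $O_n(R^{-100})$ on the surface. Up to $O(R^{-90})$, the $i$-th equation therefore expresses $\lambda$ as a function of the $i$-th angle alone. Any two angles vary independently, so $\lambda$ is constant up to this error. Each $\dot z_i$ turns through a fixed angle, so all three brackets are $O(R^{-80})$.

We take $y$-components. The $y$-component of $k-c_i$ is $v_i+O(1/R)$, where $v=10(u_1,u_2,u_3)$ for an amplifier and $v=-(c_4,c_5,c_6)$ for an emitter. We find that the vectors $(a_i/v_i)_i$, $(a_i)_i$ and $(1,1,1)$ have determinant $O_n(1/R)$. There are finitely many possible $(a_i)_i$, so for large $R$ the determinant is zero:
\begin{equation*}
\frac{a_1(a_2-a_3)}{v_1}+\frac{a_2(a_3-a_1)}{v_2}+\frac{a_3(a_1-a_2)}{v_3}=0.
\end{equation*}
The three numerators are rational and add up to zero. The ratio $(1/v_1-1/v_2)/(1/v_1-1/v_3)$ is irrational: it equals $(2+\sqrt3)/4$ for an amplifier, and for an emitter this is \eqref{irr}. So all the numerators vanish.

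Either at most one $a_i$ is nonzero, and the argument of Case B applies. Or all $a_i$ equal an integer $a$. Then $m$ is congruent to $m'-am_0+ae_k$, and the argument of Case A applies because $k$ is a local coordinate.
\end{proof}

\subsection{The lower bound} Let $m$ be as in Proposition \ref{nonres}. By Lemma \ref{generic}, $\Phi(m)\neq0$ almost surely. It is an algebraic function of a vector $\pi$ of $O_n(1)$ parameters, where we use cosines in place of angles. Moreover $|\pi|\lesssim_nR$, and the density of $\pi$ is at most $R^{O_n(1)}$.

The equations that define this function are the reactions. They do not involve $R$, and for given $n$ they have finitely many combinatorial types. For each type, the graph of $\Phi$ over all nondegenerate solutions is a semialgebraic set with finite fibers, and so lies in an algebraic hypersurface. After dividing by a power of $\Phi$, we obtain a relation
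\begin{equation*}
Q_0(\pi)+Q_1(\pi)\Phi+\dots+Q_l(\pi)\Phi^l=0,\qquad Q_0\not\equiv0,
\end{equation*}
with polynomials from a finite list that depends only on $n$.

If $|\Phi|\leq s\leq1$, then $|Q_0(\pi)|\leq R^{O_n(1)}s$. By the sublevel set estimate for a nonzero polynomial, this event has probability at most $R^{O_n(1)}s^{c(n)}$, with $c(n)>0$. There are $R^{O_n(1)}$ vectors $m$. Taking $s=R^{-C(n)}$ with $C(n)$ large, we see that the bound of Proposition \ref{nonres} fails in generation $j$ with probability at most $1/R_j\leq2^{-j}$. The Borel--Cantelli lemma, applied for each $n$, completes the proof. \qed

\end{document}
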